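\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\bM}{\mathbf M}
\newcommand{\T}{\mathsf T}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\FF}{\mathbb F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fg}{\mathfrak g}
\newcommand{\se}{\mathsf e}
\newcommand{\sK}{\mathsf K}
\newcommand{\sI}{\mathsf I}
\newcommand{\sS}{\mathsf S}
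\newcommand{\sV}{\mathsf V}
\newcommand{\sB}{\mathsf B}
\newcommand{\sR}{\mathsf R}
\newcommand{\bl}{{\boldsymbol\lambda}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\st}{\mathrm{st}}

\title[Instanton moduli with arbitrary insertions]{Gromov-Witten invariants of instanton moduli with arbitrary insertions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a closed formula for the genus $1$ Gromov-Witten invariants of the instanton moduli space $\M(r,n)$ with an arbitrary insertion. Tseng and Yan treated the divisor insertion. The formula is a sum, over $r$-colored partitions of $n$, of an explicit rational function evaluated at a solution of the Bethe equations.

It is the first case of a formula for the Gromov-Witten classes in all genera, with any number of insertions. We prove the latter for all $\M(r,n)$ and for every Nakajima quiver variety with large framing. The classes of any other Nakajima variety are obtained from it by taking a leading coefficient.
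\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\part{Introduction}

Quantum multiplication by divisors on Nakajima varieties was determined by Maulik and Okounkov \cite{MO}. Much less is explicit in positive genus. For $\Hilb^n(\CC^2)$, Pandharipande and Tseng \cite{PT} characterized the Givental $\sR$-matrix by a differential equation and an initial value. Iribar L\'opez, Pandharipande and Tseng \cite{ILPT} evaluated the genus $1$ series with a divisor insertion. They asked about other Nakajima varieties, and about an exact calculation in all genera.

Tseng and Yan \cite{TY} recently evaluated the genus $1$ divisor series of the moduli space $\M(r,n)$ of framed torsion-free sheaves on $\mathbb P^2$. For the remaining genus $1$ series they give a reconstruction procedure, which assumes that a Wronskian is nonzero. In this paper we evaluate the series of $\M(r,n)$ directly, for all insertions and in all genera. The method applies to every quiver.

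\section{Instanton moduli and quiver varieties}

\subsection{Quiver data}
Fix a finite quiver, possibly with loops, and dimension vectors $v,w$ with all $v_i>0$. Put $n=\sum v_i$, $G=\prod\mathrm{GL}(V_i)$ and
\[
\bM=\bigoplus_{e:i\to j}\Hom(V_i,V_j)\oplus\bigoplus_i\bigl(\Hom(W_i,V_i)\oplus\Hom(V_i,W_i)\bigr),
\]
where $e$ runs over the arrows of the doubled quiver. Let $\mu:\bM\to E\cong\fg$ be the moment map and $Z=\mu^{-1}(0)$. Fix a stability parameter $\theta$ with $\theta\cdot u\ne0$ for $0<u\le v$. The Nakajima variety \cite{Na} and its ambient space are
\[
\iota:\ X=\M_\theta(v,w)=Z^\st/G\ \hookrightarrow\ Y=\bM^\st/G .
\]
If all $\theta_i>0$, stability means that $V$ is generated by the image of $W$. The Jordan quiver with $\theta>0$, $v=n$, $w=r$ gives $X=\M(r,n)$.

\subsection{Torus action}
The torus $\T$ scales the arrows and the framing. Its parameters are $h$, the arrow weights $\epsilon_e$, subject only to $\epsilon_e+\epsilon_{\bar e}=h$, and the framing parameters $a$. Put $\KK=\CC(h,\epsilon,a)$ and $\cH=H^*_\T(X)\otimes\KK$. The fixed loci $X^\T$ and $Y^\T$ are proper, so $\cH$ carries a Poincar\'e pairing $\eta$.

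Let $x_1,\dots,x_n$ be the Chern roots of the tautological bundles, with $x_k$ belonging to $\mathcal V_{i(k)}$. Let $\fS$ be the Weyl group of $G$ and $\Lambda=\KK[x]^\fS$. The map $\Lambda\to\cH$ is surjective \cite{MN}. Pairing with tautological classes shows that $\iota_*$ is injective on $\cH$.

By a \emph{weight} $\chi$ we mean a member of one of the lists
\begin{align*}
\bM:&\quad x_l-x_k+\epsilon_e\quad(e:i(k)\to i(l)),\qquad x_k-a,\quad a+h-x_k\quad(a\text{ at }i(k)),\\
E:&\quad x_l-x_k+h\quad(i(k)=i(l)).
\end{align*}
Set $m_\chi=1$ in the first list and $m_\chi=-1$ in the second, and $\chi_k=\partial\chi/\partial x_k$. The \emph{roots} $\alpha$ are the $x_l-x_k$ with $k\ne l$ and $i(k)=i(l)$. Define
\[
\se(x)=\frac{\prod_\chi\chi^{m_\chi}}{\prod_\alpha\alpha},\qquad
L_{kl}(x)=\sum_\chi m_\chi\frac{\chi_k\chi_l}{\chi},\qquad
\Delta(x)=\se(x)\det L(x).
\]
Thus $L$ is the Hessian of $\Phi=\sum m_\chi\,\chi\log\chi$. We write $L^{kl}$ for its inverse.

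\subsection{Bethe equations}
A point $x$ is \emph{regular} if no weight or root vanishes at it. A \emph{Bethe solution} is a regular solution, taken modulo $\fS$, of
\begin{equation}\label{eq:bethe}
(-1)^{v_{i(k)}-1}\prod_\chi\chi^{m_\chi\chi_k}=q_{i(k)},\qquad k=1,\dots,n,
\end{equation}
in the algebraic closure of $\KK(q)$. For $\M(r,n)$, with $Q=(-1)^rq$ and $x_{kl}=x_k-x_l$, the equations read
\begin{equation}\label{eq:bethe-inst}
\prod_{\beta=1}^r\frac{x_k-a_\beta}{x_k-a_\beta-h}\prod_{l\ne k}
\frac{(x_{kl}+\epsilon_1)(x_{kl}+\epsilon_2)(x_{kl}-h)}{(x_{kl}-\epsilon_1)(x_{kl}-\epsilon_2)(x_{kl}+h)}=Q .
\end{equation}
Let $\bl=(\lambda^1,\dots,\lambda^r)$ be an $r$-colored partition of $n$, and index the variables by its boxes. Boxes of one color are partially ordered coordinatewise. By Lemma \ref{lem:roots}, there is a unique solution $\xi^\bl$ of the form
\begin{equation}\label{eq:xi}
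\xi^\bl_k=a_\beta-(i-1)\epsilon_1-(j-1)\epsilon_2+\prod_{l\ge k}y_l,\qquad k=(i,j)\in\lambda^\beta,
\end{equation}
with $0\ne y_l\in Q\KK[\![Q]\!]$. It is regular and $\det L(\xi^\bl)\neq0$.

\subsection{Weight functions}
A class in $A_*^{G\times\T}(Z)\otimes\KK$ pushes forward to a class on $\bM$, that is, to a polynomial $s\in\Lambda$. We call $f=s/e(E)$ \emph{admissible}, and write $[f]\in\cH$ for the restriction of the class to $X$. It depends only on $f$, since $\iota_*[f]=s|_Y$. Every $f\in\Lambda$ is admissible, by means of the localized Euler class of $E$, and then $[f]$ is the usual tautological class.

An admissible $f$ is a \emph{weight function} if
\begin{equation}\label{eq:window}
\deg_zf(x+zd)<\ell(d):=\tfrac12\deg_z\se(x+zd)\qquad\text{for all }0\ne d\in\mathbb Z^n .
\end{equation}
For $\M(r,n)$ we have $\ell(d)=r\cdot\#\{k:d_k\ne0\}$. So any symmetric polynomial of degree less than $r$ in each variable is a weight function. For $r\ge2$ this includes $x_1+\dots+x_n$, which represents the divisor $H$.

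Put $x_0=y_0=0$. Each nonconstant factor of $\se$ has linear part $x_l-x_k$ with $0\le k\ne l\le n$. A total order $\prec$ on $\{0,\dots,n\}$ therefore gives a factorization $\se=\se^+_\prec\,\se^0\,\se^-_\prec$ into the factors with $k\prec l$, the constant factors, and the factors with $l\prec k$. Define
\begin{equation}\label{eq:K}
\sK(x,y)=\sum_{\sigma\in\fS}\ \sum_\prec\
\frac{\se^+_\prec(x)\ \se^0\ \se^-_\prec(y_{\sigma(1)},\dots,y_{\sigma(n)})}
{\prod_{k\lessdot l}\,(x_l-x_k-y_{\sigma(l)}+y_{\sigma(k)})}\,.
\end{equation}
Here $\sigma(0)=0$, and $k\lessdot l$ means that $l$ is the successor of $k$ for $\prec$.

\begin{proposition}\label{prop:K}
There are weight functions $f_j,g_j$ such that $\sK(x,y)=\sum_jf_j(x)g_j(y)$ and $\sum_j[f_j]\otimes[g_j]$ is the class of the diagonal of $X$.
\end{proposition}

Consequently \emph{every class in $\cH$ has an explicit weight function}: the class of $\gamma\in\Lambda$ is represented by $\int_Y\sK(x,y)\,e(E)(y)\,\gamma(y)$, the integral being taken in $y$.

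\section{Results}

\subsection{Gromov-Witten theory}
A curve class $\beta$ is recorded by $q^\beta=\prod q_i^{\deg\mathcal V_i}$. The notation $[\![q]\!]$ refers to a strictly convex cone containing the degrees of all quasimaps to $Y$; for $\theta>0$ it is the positive orthant. For $2g-2+N>0$ let
\[
\Omega^X_{g,N}:\cH^{\otimes N}\longrightarrow H^*(\Mbar_{g,N})\otimes\KK[\![q]\!]
\]
be the $\T$-equivariant Gromov-Witten classes, summed over all degrees. Write $\langle\gamma\rangle_1=\int_{\Mbar_{1,1}}\Omega^X_{1,1}(\gamma)$.

\subsection{Genus one}
Repeated indices are summed in this subsection. Put $(\chi,\chi')=L^{kl}\chi_k\chi'_l$ and
\begin{align*}
\cD f&=\tfrac12L^{kl}\bigl(\partial_kf\,\partial_l\log\Delta-\partial_k\partial_lf\bigr),\\
\nu&=\frac1{12}\sum_\chi\frac{m_\chi}\chi+\frac14\sum_\chi m_\chi\frac{(\chi,\chi)^2}{\chi^3}
-\frac1{12}\sum_{\chi,\chi'}m_\chi m_{\chi'}\frac{(\chi,\chi')^3}{\chi^2\chi'^2}\\
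&\qquad+\frac14L^{kl}\partial_k\partial_l\log\se-\frac18L^{kl}\,\partial_k\log\Delta\ \partial_l\log\Delta .
\end{align*}

\begin{theorem}[Genus one, arbitrary insertion]\label{thm:one}
Let $r,n\ge1$. If $\gamma$ is any class on $\M(r,n)$ and $f$ is any weight function with $[f]=\gamma$, then
\[
\langle\gamma\rangle_1=\sum_{|\bl|=n}\left[\frac1{24}\cD f-\frac f2\Bigl(\nu+\frac{\cD_x\sK(x,y)|_{y=x}}{\Delta}\Bigr)\right]_{x=\xi^\bl}.
\]
\end{theorem}

The formula includes the degree $0$ term.

\begin{example}[Charge one]
Put $p=\epsilon_1\epsilon_2$. For $n=1$ and any polynomial $f$ of degree less than $r$, the theorem becomes
\[
-24\,\langle[f]\rangle_1=\sum_\xi\left[\frac1{2L}\Bigl(f'-f\frac{L'}L\Bigr)'-\frac{f'\se'}{2L\se}+\Bigl(\frac L2+\frac hp-\frac1h\Bigr)f\right]_{x=\xi},
\]
summed over the zeros of $\prod(x-a_\beta)-Q\prod(x-a_\beta-h)$. For $f=x$ and $r\ge2$, summation by residues gives
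\[
\frac hp\Bigl(\sum_\beta a_\beta-\frac{rhQ}{1-Q}\Bigr)+\sum_{\beta<\beta'}\frac{h^2+(a_\beta+a_{\beta'})h}{h^2-(a_\beta-a_{\beta'})^2},
\]
in agreement with \cite{TY}.
\end{example}

\begin{example}[Two points]
For $\Hilb^2(\CC^2)$ with $a_1=0$, formula \eqref{eq:K} gives $\sK=2p^2-2p\,f(x)f(y)$, where $f=p\,(x_1+x_2-h)/(h^2-x_{12}^2)$ is a weight function for $H$.
\end{example}

\subsection{All genera}
Let $\xi$ be a Bethe solution with $\det L(\xi)\ne0$, and let $\Phi_{\ge3}$ be the part of order at least $3$ of the Taylor series of $\Phi$ at $\xi$. With $B_{2j}$ the Bernoulli numbers, set
\begin{gather*}
\sB(x;z)=\exp\Bigl(\sum_\chi m_\chi\sum_{j\ge1}\frac{B_{2j}}{2j(2j-1)}\frac{z^{2j-1}}{\chi^{2j-1}}\Bigr),\\
\sI_\xi(f;z)=\exp\Bigl(-\frac z2\sum_{k,l}L^{kl}(\xi)\,\partial_k\partial_l\Bigr)
\left[e^{\Phi_{\ge3}/z}\Bigl(\frac{\se(x)}{\se(\xi)}\Bigr)^{-1/2}\sB(x;z)\,f(x)\right]_{x=\xi}.
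\end{gather*}
This formal Gaussian integral is a power series in $z$. Each coefficient is a finite sum of rational functions of $\xi$, and
\begin{equation}\label{eq:first-order}
\sI_\xi(f;z)=f(\xi)+z\,(\cD f+\nu f)(\xi)+O(z^2).
\end{equation}
Define $t_j(\xi)$ by $\sum_{j\ge1}t_j(\xi)z^j=-\log\sI_\xi(1;z)$, and put
\begin{equation}\label{eq:edge}
\mathsf E_{\xi,\xi'}(z,z')=\frac{\delta_{\xi,\xi'}\,\Delta(\xi)-\bigl(\sI_\xi(\,\cdot\,;z)\otimes\sI_{\xi'}(\,\cdot\,;z')\bigr)\sK}{z+z'} .
\end{equation}

\begin{theorem}[All genera]\label{thm:all}
Assume one of the following.
\begin{enumerate}
\item[(a)] $X=\M(r,n)$ with $r,n\ge1$, and $\fB=\{\xi^\bl:|\bl|=n\}$.
\item[(b)] The quiver and $\theta$ are arbitrary, $w_i\ge3n$ for all $i$, and $\fB$ is the set of all Bethe solutions.
\end{enumerate}
Then $|\fB|=\dim\cH$, $\det L$ is nonzero on $\fB$, and \eqref{eq:edge} is a power series. For all weight functions $f_1,\dots,f_N$,
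\begin{equation}\label{eq:main}
\begin{split}
\Omega^X_{g,N}([f_1],\dots,[f_N])=\sum_{\Gamma}\sum_{\xi}\frac{(\mathrm{gl}_\Gamma)_*}{|\mathrm{Aut}\,\Gamma|}
\Bigl[&\prod_{\mathsf v}\Delta(\xi_{\mathsf v})^{g_{\mathsf v}-1}e^{\sum_jt_j(\xi_{\mathsf v})\kappa_j}\\
&\times\prod_{j=1}^N\sI_{\xi_{\mathsf v(j)}}(f_j;\psi_j)\prod_{\mathrm{edges}\ \mathsf v\mathsf v'}\mathsf E_{\xi_{\mathsf v},\xi_{\mathsf v'}}(\psi,\psi')\Bigr].
\end{split}
\end{equation}
Here $\Gamma$ runs over stable graphs of genus $g$ with $N$ legs, $\mathrm{gl}_\Gamma$ is the gluing map, and $\xi$ runs over maps from the vertices of $\Gamma$ to $\fB$.
\end{theorem}

Now let $X=\M_\theta(v,w)$ be arbitrary. Choose an even $r'\ge3n$ exceeding $\ell(\delta)$ for all $\delta\in\{0,1\}^n$. Let $X'$ be obtained by adding $r'$ framing lines at each vertex, so that Theorem \ref{thm:all}(b) applies to $X'$. Write the new framing parameters as $t+b$, where $t$ is common to all of them and the $b$ are independent. For a weight function $f$ of $X$ put
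\[
f^\sharp=f\cdot\prod_k\ \prod_{b\text{ at }i(k)}(t+b+h-x_k).
\]

\begin{theorem}[Arbitrary framing]\label{thm:limit}
The function $f^\sharp$ is a weight function of $X'$. Coefficientwise in $q$,
\[
\Omega^X_{g,N}([f_1],\dots,[f_N])=\lim_{t\to\infty}t^{-r'n(2g-2+N)}\,\Omega^{X'}_{g,N}([f_1^\sharp],\dots,[f_N^\sharp]).
\]
\end{theorem}

\subsection{Strategy of proof}
Formula \eqref{eq:main} says that the Gaussian integrals $\sI_\xi$ are the rows of the inverse $\sR$-matrix. A general quiver variety has non-isolated fixed points, so localization does not give all rows. With large framing, however, there is one very simple fixed point, and we compute the row attached to it. We then show that quantum cohomology is a field over a suitable field of definition. Galois conjugation carries our row to all the others. Small framing is reached by a limit.

\subsection{Earlier work}
Stationary phase expansions of $\sR$-matrices go back to Givental \cite{Gi}. The link between Nakajima varieties and Bethe equations is due to Nekrasov and Shatashvili \cite{NS}; see also \cite{PSZ}. Weight functions with denominator $e(E)$ were introduced for general quivers, in $K$-theory, by Aganagic and Okounkov \cite{AO}; see \cite{BD} for cohomology. Proposition \ref{prop:vertex} is a cohomological form of the main theorem of \cite{AO}, proved by their rigidity method, and \eqref{eq:vertex} is an abelianization formula of the kind found in \cite{We}.

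Compactifications of the gauge group are used to glue bundles at nodes in \cite{FTT}. Formula \eqref{eq:K} and the identity $\sK(\xi,\xi)=\Delta(\xi)$ are analogues of Korepin's scalar product and norm formulas \cite{Ko}. Power series solutions of \eqref{eq:bethe-inst} are studied in \cite{PW,Sc}. The large framing limit and the index count in Section \ref{sec:limit} adapt ideas of \cite{TY}.

\begin{remark}
For $\gamma=H$ the theorem of \cite{TY} evaluates the sum in Theorem \ref{thm:one} in elementary terms. We neither use nor reprove that evaluation. We also do not know whether the limit in Theorem \ref{thm:limit} can be avoided for every quiver, as it can for the Jordan quiver.
\end{remark}

\part{Large framing}

\section{Proof of Proposition \ref{prop:K}}

In this section $w$ is arbitrary. The hyperplanes $d_k=d_l$, where $0\le k<l\le n$ and $d_0=0$, cut out a smooth complete fan in the cocharacter space of $G$. It is $\fS$-invariant and refines the Weyl chambers. So it defines a smooth complete toroidal embedding $\overline G$ of $G$ \cite[Section 6.2]{BK}. This is covered by $G\times G$-translates of open sets $U^-\times S\times U$, where $U,U^-$ are opposite maximal unipotent subgroups and $S$ is an affine toric chart.

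The maximal cones are indexed by the orders $\prec$. The fixed points in $\overline G$ of the maximal torus of $G\times G$ are indexed by the pairs $(\sigma,\prec)$. At $(1,\prec)$ the tangent weights are
\[
x_l-x_k-y_l+y_k\quad(k\lessdot l),\qquad x_l-x_k,\quad y_k-y_l\quad(k\prec l,\ x_l-x_k\text{ a root}).
\]

Let $A$ be $\bM$ or $E$. For each character of the maximal torus occurring in $A$, either it or its inverse is regular on $S$. Hence the graphs $\{(g\cdot m,m)\}\subset A\oplus A$ extend to a subbundle $\mathcal G_A$ over $\overline G$. Let $\mathcal Q_A$ be the quotient bundle. At $(1,\prec)$, a weight $\chi$ of $A$ with linear part $x_l-x_k$ contributes to $\mathcal Q_A$ the weight $\chi(x)$ if $k\prec l$, and $\chi(y)$ otherwise.

By continuity, $(\mu,\mu)$ maps the total space of $\mathcal G_\bM$ to $\mathcal G_E$. The zero locus of this section is proper over $Z\times Z$. Pushing forward its localized Euler class gives $\kappa\in A_*^{G\times G\times\T}(Z\times Z)$. By localization on $\overline G$, the image of $\kappa$ on $\bM\times\bM$ is
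\begin{equation}\label{eq:kappa}
\int_{\overline G}e(\mathcal Q_\bM)\,e(\mathcal G_E)=e(E)(x)\ e(E)(y)\ \sK(x,y).
\end{equation}

Expand \eqref{eq:kappa} in a basis of symmetric polynomials in $y$. The push-forward factors through $Z\times\bM$, so every coefficient, divided by $e(E)(x)$, is admissible. The linear parts of the factors of $\se$ are symmetric under negation, so $\se^+_\prec(x+zd)$ has degree $\ell(d)$. If $d\ne0$, some factor of the denominator in \eqref{eq:K} involves $z$. Thus the coefficients satisfy \eqref{eq:window}. The same holds with $x$ and $y$ exchanged, so $\sK$ lies in the tensor square of the space of weight functions.

Finally, $G$ acts freely and properly on $\bM^\st$. Hence $G\times\bM^\st$ is closed, as well as dense, in the part of $\mathcal G_\bM$ over $\bM^\st\times\bM^\st$. So $\kappa$ restricts to the diagonal of $X$. \qed

\section{Vertex functions}

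For the rest of this Part assume $w_i\ge3n$ for all $i$. Then $Z$ is an integral complete intersection, because composition $\Hom(W_i,V_i)\times\Hom(V_i,W_i)\to\mathrm{End}(V_i)$ is flat with integral fibers when $w_i\ge2v_i$. Also, for $d\ne0$,
\begin{equation}\label{eq:ell}
\ell(d)\ge\sum_{k:\,d_k\ne0}\bigl(w_{i(k)}-2(n-1)\bigr)\ge n+2 .
\end{equation}
So the elementary symmetric functions generating $\Lambda$ are weight functions, and so is $1$.

\subsection{The fundamental solution}
Let
\[
\sS(z)\gamma=\gamma+\sum_{\beta\ne0}q^\beta\,\ev_{1*}\Bigl(\frac{\ev_2^*\gamma}{z-\psi_1}\cap[\Mbar_{0,2}(X,\beta)]^\vir\Bigr).
\]
With $H_i=c_1(\mathcal V_i)$ and $\vartheta_i=q_i\partial/\partial q_i$, we have the standard identities
\begin{equation}\label{eq:qde}
\sS(-z)^*\sS(z)=1,\qquad(z\vartheta_i+H_i)\,\sS(z)\gamma=\sS(z)(H_i\star\gamma).
\end{equation}

Put $[\chi]_j=\prod_{i\le j}(\chi+iz)/\prod_{i\le0}(\chi+iz)$. For $d\in\mathbb Z^n$ put $q^d=\prod q_{i(k)}^{d_k}$, $\chi\cdot d=\sum\chi_kd_k$, and
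\[
J_d(x)=\prod_\chi[\chi]_{\chi\cdot d}^{-m_\chi}\ \prod_\alpha[\alpha]_{\alpha\cdot d}.
\]
Then $\deg_zJ_d=-\ell(d)$ and $J_{d+d'}(x)=J_d(x)J_{d'}(x+zd)$.

Superscripts such as $\bM^{<0}$ refer to the sign of the pairing with $d$. Let $P_d$ be the parabolic subgroup with Lie algebra $\fg^{\ge0}$, and let $J_d^{\rm mov}$ be the product of the factors of $J_d$ involving $z$. For $f=s/e(E)$,
\begin{equation}\label{eq:term}
e(E)\,J_d\,f(x+zd)=\frac{e(\bM^{<0})}{e(\fg^{<0})}\cdot e(E^{>0})\,J_d^{\rm mov}\,\frac{s(x+zd)}{e(E^{\ne0})(x+zd)} .
\end{equation}
The sum of \eqref{eq:term} over the $\fS$-orbit of $d$ is a push-forward along $G\times_{P_d}\bM^{\ge0}\to\bM$. So it lies in $\Lambda(\!(z^{-1})\!)$, and it vanishes on $Y$ unless $\bM^{\ge0}$ contains a stable point. By boundedness of quasimaps to $Y$, finitely many orbits survive in each degree.

\begin{proposition}\label{prop:vertex}
For admissible $f$ there is a unique $\sV(f;z)\in\cH(\!(z^{-1})\!)[\![q]\!]$ with
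\begin{equation}\label{eq:vertex}
\iota_*\sV(f;z)=\sum_{d\in\mathbb Z^n}q^d\,e(E)\,J_d\,f(x+zd)\Big|_Y .
\end{equation}
The class $\hat f(z)=\sS(z)^{-1}\sV(f;z)$ lies in $\cH[z][\![q]\!]$. If $f$ is a homogeneous polynomial in all variables, the coefficients of $\hat f$ lie in $H_\T^*(X)[z]$ and have the degree of $f$. If $f$ is a weight function, then $\hat f=[f]$.
\end{proposition}

\begin{proof}
By \cite[Section 6]{Br} and equivariant resolution of singularities, we may assume that $f$ comes from a class $\pi_*\omega$. Here $\pi:\widetilde Z\to Z$ is proper and equivariant, $\widetilde Z$ is smooth, and $\omega$ is an equivariant class on $\widetilde Z$.

Let $\mathfrak X=[Z/G]$. Let $\mathrm{QM}$ be the space of quasimaps from $\mathbb P^1$ to $\mathfrak X$ relative to $\infty$ \cite{CKM,Ok}. In each degree $\ev_\infty:\mathrm{QM}\to X$ is proper. A quasimap $\phi$ lands generically in $X$, so $\phi^*T_{\mathfrak X}$ has no cohomology in degree $-1$ and torsion cohomology in degree $1$. Hence $R\Gamma(\phi^*T_{\mathfrak X}(-0))$ is concentrated in degrees $0$ and $1$, and $\ev_0:\mathrm{QM}\to\mathfrak X$ is quasi-smooth. The derived fiber product $\mathrm{QM}\times_{\mathfrak X}[\widetilde Z/G]$ therefore has a virtual class, and it is proper over $X$ in each degree.

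Let $\CC^*$ rotate $\mathbb P^1$ with weight $z$ at $0$. Define $\hat f$ for the moment as the push-forward to $X$ of $\omega$ times this virtual class. It is polynomial in $z$, and it has the asserted degree since $c_1(T_{\mathfrak X})=0$. As in \cite[Section 7]{Ok} and \cite{CK}, virtual localization factors it as
\[
\hat f=\sS^{0+}(-z)^*\,\sV(f;z).
\]
Here $\sS^{0+}$ is the quasimap analogue of $\sS$, and $\sV$ is the contribution of the locus with no bubble at $\infty$.

On that locus, the fixed quasimaps are $\tau\mapsto\tau^d\cdot m$ with $m\in\bM^{\ge0}$ stable. Their value at $0$ is the component of $m$ in $\bM^0$. The corresponding fixed locus in the fiber product is the derived zero locus of $\mu^{>0}\in E^{>0}$ in $(\widetilde Z^d\times\bM^{>0})^\st/P_d$. The virtual tangent space is $R\Gamma(\phi^*T_{\mathfrak X})+(T_{\widetilde Z}-\bM+E)|_0$, and the moving part of its first summand contributes $J_d^{\rm mov}$. Localization for $\pi$ with respect to the cocharacter $d$ gives
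\[
\pi^d_*\frac{\omega}{e(N_{\widetilde Z^d})}=\frac{s(x+zd)}{e(\bM^{\ne0})(x+zd)} .
\]
So $\omega$ and the second summand together contribute $s(x+zd)/e(E^{\ne0})(x+zd)$. The equation $\mu^{>0}=0$ contributes $e(E^{>0})$. By \eqref{eq:term}, this proves \eqref{eq:vertex}.

By \eqref{eq:ell}, the $I$-function $\sV(1;z)$ is $1+O(z^{-2})$. In this situation Zhou's wall-crossing theorem \cite[Section 1.11]{Zh}, whose proof is equivariant, says that genus $0$ two-point descendent invariants of quasimaps and of stable maps agree. Thus $\sS^{0+}=\sS$.

If $f$ is a weight function, all terms of \eqref{eq:vertex} with $d\ne0$ are $O(z^{-1})$. So $\hat f=[f]+O(z^{-1})$. Being polynomial in $z$, it equals $[f]$.
\end{proof}

\subsection{The field of definition}
Let $A_i(y)=\prod(y-a)$, the product over the framing parameters at $i$. Let $\FF$ be the field of rational functions in $h$, $\epsilon$ and the coefficients of the $A_i$, over the fraction field of $\CC[\![q]\!]$. It is a subfield of $\mathrm{Frac}\,\KK[\![q]\!]$. The classes in $H_\T^*(X)$ that are symmetric in the framing parameters at each vertex span an $\FF$-form $\cH_\FF$ of $\cH\otimes\mathrm{Frac}\,\KK[\![q]\!]$.

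The maps $f\mapsto\hat f$ and $\Omega^X_{g,N}$ are defined over $\FF$. Indeed, they are equivariant for $\prod\mathrm{GL}(W_i)$. Moreover, evaluation maps are proper and virtual dimensions do not depend on $\beta$. So for fixed homogeneous insertions, all coefficients of the push-forward to $X$ along one evaluation map lie in a single finite-dimensional graded piece of $H_\T^*(X)$.

Let $\mathfrak a$ be the kernel of the map $\FF[x]^\fS\to\cH_\FF$, $f\mapsto\hat f(0)$. This map is surjective, since it reduces to $f\mapsto[f]$ at $q=0$. Localization on the space of all quasimaps from $\mathbb P^1$ gives
\[
\sum_\beta q^\beta\int_{[\mathrm{QM}(\mathbb P^1,\beta)]^\vir}\ev_0^*f\ \ev_\infty^*g=\eta\bigl(\sV(f;z),\sV(g;-z)\bigr)=\eta\bigl(\hat f(z),\hat g(-z)\bigr).
\]
At $z=0$ the left side depends only on $fg$. Since $\eta$ is nondegenerate, $\mathfrak a$ is an ideal. It defines an $\FF$-scheme $\Sigma$ of length $\dim\cH$.

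\section{Counting Bethe solutions}

For $C\subset\{1,\dots,n\}$ let $\delta_C$ be its indicator vector and $q^C=q^{\delta_C}$. Let $P^\pm_C$ be the product of the weights of $\bM$ pairing to $\pm1$ with $\delta_C$, and of the roots and weights of $E$ pairing to $\mp1$. Then \eqref{eq:bethe} is the equation $P^+_C=q^CP^-_C$ for $C=\{k\}$.

\subsection{Clusters}
Let $\mathbb L$ be the lattice spanned by $h$ and the $\epsilon_e$. A \emph{pattern} is a partition of $\{1,\dots,n\}$ into \emph{free} clusters $C_1,\dots,C_m$ and \emph{bound} clusters, together with offsets $\omega_k\in\mathbb L$ and a distinct framing parameter $a$ for each bound cluster. It prescribes the substitution
\[
x_k=y_j+\omega_k\quad(k\in C_j),\qquad x_k=a+\omega_k\quad(k\text{ in the cluster bound to }a).
\]
Let $A_i^\circ$ be $A_i$ with the bound parameters removed, so that $\deg A_i^\circ\ge2n$. Let $\mathrm{mult}_j(i,\omega)$ be the number of $k\in C_j$ with $i(k)=i$ and $\omega_k=\omega$. The polynomials $A_i^\circ$ enter $P^+_{C_j}/P^-_{C_j}$ through the factor
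\[
\prod_{i,\omega}A_i^\circ(y_j+\omega)^{n_j(i,\omega)},\qquad n_j(i,\omega)=\mathrm{mult}_j(i,\omega)-\mathrm{mult}_j(i,\omega+h).
\]
The numbers $\mathrm{mult}_j$ and the numbers $n_j$ have the same greatest common divisor $g_j$. Dividing all multiplicities by $g_j$, we write $P^+_{C_j}/P^-_{C_j}=F_j^{g_j}$. For roots of unity $\zeta_j$, consider the system
\begin{equation}\label{eq:fused}
F_j(y)=\zeta_j\,q^{C_j/g_j},\qquad j=1,\dots,m .
\end{equation}
We only consider solutions at which all $P^\pm_{C_j}$ are nonzero and, for each $i$, the formally distinct arguments $y_j+\omega_k$, $y_j+\omega_k-h$ of $A_i^\circ$ are distinct.

\begin{lemma}\label{lem:conj}
The solutions of \eqref{eq:fused} in $\overline\FF$ are simple, and they are conjugate under automorphisms fixing $\FF$ and the bound parameters. In particular, the Bethe solutions are conjugate over $\FF$ and have $\det L\ne0$.
\end{lemma}

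\begin{proof}
Work over $\mathrm{Frac}\,\CC[\![q]\!]$, and regard $h$, $\epsilon$, the bound parameters and the coefficients of the $A_i^\circ$ as unknowns together with $y$. Each $A_i^\circ$ is evaluated at no more than $2n$ distinct points. Its values there are part of a system of affine coordinates on the space of monic polynomials. In these coordinates, each equation \eqref{eq:fused} sets a primitive monomial equal to a nowhere vanishing function of $y,h,\epsilon$ and the bound parameters. Different equations involve disjoint sets of coordinates.

So the total space of solutions is smooth and irreducible, and its dimension is the number of parameters. Its generic fiber over the parameters is therefore empty or the spectrum of a finite field extension. For the last assertion take $n$ free singletons; then $L$ is the logarithmic Jacobian matrix of the system.
\end{proof}

\subsection{The lower bound}

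\begin{proposition}\label{prop:count}
There are at least $\dim\cH$ Bethe solutions.
\end{proposition}

\begin{proof}
Neither \eqref{eq:bethe} nor the Betti numbers of $X$ depend on $\theta$ \cite{Na,CV}. So assume $\theta>0$. We show that $\Sigma$ is a subscheme of the scheme of Bethe solutions, which is reduced by Lemma \ref{lem:conj}.

\smallskip\noindent{\bf Step 1:} {\it relations.}
Let $g$ be a polynomial invariant under the stabilizer $\fS_C$ of $C$, and let $\Sym$ denote summation over its cosets. We claim that
\begin{equation}\label{eq:relation}
\Sym\bigl(g\,(P^+_C-q^CP^-_C)\bigr)\in\mathfrak a .
\end{equation}
We have $J_{\delta_C}(x)=P^-(x,z)/P^+(x+z\delta_C,z)$ for $\fS_C$-invariant polynomials $P^\pm$ that specialize to $P_C^\pm$ at $z=0$. The claim follows from
\[
q^C\,\sV\bigl(\Sym(g(x)P^-)\bigr)=\sV\bigl(\Sym(g(x-z\delta_C)P^+)\bigr).
\]
To prove this, expand both sides by \eqref{eq:vertex} as sums over pairs $(d,C')$ with $C'\in\fS C$. The cocycle property of $J_d$ matches the term $(d,C')$ on the left with the term $(d+\delta_{C'},C')$ on the right. The rearrangement is legitimate: as after \eqref{eq:term}, each $\fS$-orbit of pairs contributes an element of $\Lambda(\!(z^{-1})\!)$, and finitely many in each degree are nonzero on $Y$.

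Suppose that $\xi\in\overline\FF{}^n$ represents a point of $\Sigma$ and that its stabilizer is contained in $\fS_C$. Choosing $g$ to be $1$ on $\fS_C\xi$ and $0$ on the rest of $\fS\xi$ gives
\begin{equation}\label{eq:cluster}
P^+_C(\xi)=q^CP^-_C(\xi).
\end{equation}
If $\xi$ is regular, the same choice made to high order shows that \eqref{eq:bethe} holds in the local ring of $\Sigma$. It remains to prove that every such $\xi$ is regular.

\smallskip\noindent{\bf Step 2:} {\it a convenient conjugate.}
Group the coordinates of $\xi$ by their cosets modulo $\mathbb L$, and call a cluster bound if its coset contains a framing parameter. This is a pattern. By \eqref{eq:cluster}, $\xi$ solves \eqref{eq:fused} for suitable $\zeta_j$.

For each free cluster choose any pair $(i_j,\omega^j)$ with $n_j(i_j,\omega^j)>0$. Choose distinct unbound framing parameters $a^j$ at the vertices $i_j$, and put $y_j+\omega^j=a^j+\rho_j$. Then $F_j$ is a positive power of $\rho_j$ times a unit of $\KK[\![\rho]\!]$. By the inverse function theorem, \eqref{eq:fused} has a solution in Puiseux series with $\rho_j\ne0$ and $\rho_j|_{q=0}=0$. By Lemma \ref{lem:conj}, the resulting point $\xi'$ is conjugate to $\xi$. So it lies in $\Sigma$.

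Take polynomials lifting a basis of $\cH$. In this basis, multiplication by $g\in\Lambda$ modulo $\mathfrak a$ has a matrix over $\KK[\![q]\!]$ which reduces to cup product with $[g]$. Hence $g(\xi'|_{q=0})$ is an eigenvalue of $[g]\cup$ for every $g$. It follows that $\xi'|_{q=0}$ is the list of $\T$-weights of $\bigoplus\mathcal V_i$ at a fixed point of $X$.

\smallskip\noindent{\bf Step 3:} {\it comparison with fixed points.}
Give each $\epsilon_e$ height $1$ and $h$ height $2$. At a fixed point $V$ is generated by $W$. So if $a+\mathbb L$ contains any $\T$-weights of $V$, the unique highest one is $a$. It occurs once, at the vertex of $a$. Each of the others is obtained from another by subtracting some $\epsilon_e$.

For a free cluster, this shows that $(i_j,\omega^j)$ is its unique highest member. As the pair was arbitrary, there is only one pair with $n_j>0$. But the highest member at each vertex, in each class modulo $\mathbb Zh$, has $n_j>0$. So the cluster lies in one class modulo $\mathbb Zh$. Since $\epsilon_e\notin\mathbb Zh$, it is a singleton.

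A cluster $C$ bound to $a$ contains $a$, at the vertex of $a$, and does not contain $a+h$. Then $P_C^+(\xi)=0$ and $P_C^-(\xi)\ne0$, contradicting \eqref{eq:cluster}. So all clusters are free singletons, and $\xi$ is regular.
\end{proof}

\section{Proof of Theorem \ref{thm:all}(b)}

\subsection{One fixed point}
Choose distinct framing parameters $a^k$ at the vertices $i(k)$. Let $\fp\in X^\T$ be the direct sum of $n$ one-dimensional representations, the $k$-th being attached to the framing line $a^k$. Put $\rho_k=x_k-a^k$ if $\theta_{i(k)}>0$, and $\rho_k=a^k+h-x_k$ otherwise. The Chern roots at $\fp$ are given by $\rho=0$, and the $\rho_k$ are the only weights or roots vanishing there. So $\fp$ is isolated.

At any fixed point, the coefficient of $a$ in $\sum H_i$ is the dimension of the summand attached to the line $a$. These dimensions single out $\fp$. Hence $\sum H_i|_\fp$ is a simple eigenvalue of cup product with $\sum H_i$. Let $\sB_\fp(z)$ be the series $\sB$ formed from the weights of $T_\fp X$.

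\begin{lemma}\label{lem:laplace}
There are a Bethe solution $\xi\in\KK[\![q]\!]^n$ and a series $\mathsf u\in\KK[\![q]\!]$ without constant term such that, for admissible $f$,
\begin{equation}\label{eq:laplace}
\sV(f;-z)|_\fp=e^{-\mathsf u/z}\Bigl(\frac{e(T_\fp X)}{\Delta(\xi)}\Bigr)^{1/2}\sB_\fp(z)^{-1}\,\sI_\xi(f;z).
\end{equation}
The left side is expanded at $z=0$. The square root lies in $\KK[\![q]\!]$ and has constant term $1$. Moreover $\sI_\xi(f;z)\in\KK[\![q,z]\!]$, with value $\sB_\fp(z)\,[f]|_\fp$ at $q=0$.
\end{lemma}

\begin{proof}
Since $e(E)|_\fp\ne0$, we may evaluate \eqref{eq:vertex} at $\fp$ term by term. The weights $\rho_k$ produce factorials. For any other weight, $[\chi]_j=z^j\,\Gamma(1+j+\chi/z)/\Gamma(1+\chi/z)$ is expanded at $z=0$ by Stirling's series. A pair of roots contributes $(-1)^j(\alpha+jz)/\alpha$. The result has the form
\begin{equation}\label{eq:poisson}
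\sV(f;z)|_\fp=\sum_{j\in\mathbb Z_{\ge0}^n}\frac{y^j}{j!\,z^{|j|}}\Bigl(e^{F(\rho,z)/z}f\Bigr)\Big|_{\rho=zj}.
\end{equation}
Here $y_k\in\KK^\times q_{i(k)}^{\pm1}$, with the sign of $\theta_{i(k)}$, and $F\in\KK[\![\rho,z]\!]$ satisfies $F(0,z)=0$ and $F(\rho,0)=O(\rho^2)$.

For any such $F$, and independent $y_k$, the sum \eqref{eq:poisson} equals the formal Laplace expansion of
\begin{equation}\label{eq:integral}
\int e^{F/z}f\,\prod_k\frac{(y_k/z)^{\rho_k/z}}{\Gamma(1+\rho_k/z)}\,\frac{d\rho_k}z
\end{equation}
at the critical point $\rho_k=y_k\exp\partial_kF(\rho,0)$. For $F=0$ and polynomial $f$, this is Laplace's method for the Poisson distribution, with $y_k>0$ and $z\to0^+$. In general replace $F$ by $\tau F$. A formal Gaussian integral is unchanged when its center is moved to the perturbed critical point, so each order in $\tau$ is an instance of the case $F=0$. Let $\mathsf u\in\KK[\tau][\![y]\!]$ be the critical value. After division by $e^{\mathsf u/z}$, the coefficient of each monomial in $y,z$ on either side is polynomial in $\tau$ and involves finitely many coefficients of $F$ and $f$. So we may put $\tau=1$.

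By Stirling's formula, the integrand of \eqref{eq:integral} is a constant times
\[
e^{-(\Phi+\text{linear})/z}\,\se^{-1/2}\,\sB(x;z)^{-1}f,
\]
and the critical point equations are \eqref{eq:bethe}. The critical point is regular because $\rho_k\ne0$. Collecting the constants and replacing $z$ by $-z$ gives \eqref{eq:laplace}. The last two assertions hold because $\det L$ is $\prod\rho_k^{-1}$ times a series with constant term $1$, and \eqref{eq:poisson} is a power series in $y$.
\end{proof}

\subsection{Quantum cohomology}
Let $f$ be a weight function and $\gamma=[f]$. By Proposition \ref{prop:vertex}, the left side of \eqref{eq:laplace} is $\sS(-z)\gamma|_\fp$. So $\sI_\xi(f;z)$ depends only on $\gamma$, and so does $\varphi(\gamma):=f(\xi)$. The leading term of \eqref{eq:qde} gives
\[
\varphi(H_i\star\gamma)=(H_i|_\fp+\vartheta_i\mathsf u)\,\varphi(\gamma).
\]
Thus $\varphi$ is an eigenfunctional of $\sum H_i\star$ for an eigenvalue that is simple at $q=0$. Also $\varphi(1)=1$. Hence $\varphi$ is an algebra homomorphism. Its idempotent $\mathbf e$ lies in $\cH[\![q]\!]$ and reduces to $[\fp]/e(T_\fp X)$.

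By averaging, classes in $\cH_\FF$ have weight functions defined over $\FF$. So $\varphi$ maps $\cH_\FF$ into the field generated over $\FF$ by the symmetric functions of $\xi$. It is surjective by \eqref{eq:ell}. This field has degree $|\fB|$ by Lemma \ref{lem:conj}, and $|\fB|\ge\dim\cH$ by Proposition \ref{prop:count}. Therefore $\varphi$ is an isomorphism. In particular quantum cohomology is semisimple, and its characters are the Galois conjugates $[f]\mapsto f(\xi')$, $\xi'\in\fB$.

Restrict the identity $\sS(z)\sS(-z)^*=1$ to $(\fp,\fp)$ and let $z\to0$. By Proposition \ref{prop:K} and \eqref{eq:laplace}, this gives $\sK(\xi,\xi)=\Delta(\xi)$. The left side is the value of $\varphi\otimes\varphi$ on the diagonal class. So
\begin{equation}\label{eq:norm}
\eta(\mathbf e,\mathbf e)^{-1}=\Delta(\xi).
\end{equation}

\subsection{The $\sR$-matrix}
By Teleman's theorem \cite{Te}, a semisimple cohomological field theory with unit is obtained from its degree $0$ part by the action of a unique symplectic $\sR(z)=1+O(z)$. We apply this over $\overline\FF$, with the conventions of \cite[Section 2]{PPZ}. Let $\mathsf r_{\xi'}(z)$ be the composition of $\sR(z)^{-1}$ with the character $\xi'$. In view of \eqref{eq:norm}, the action is the graph sum \eqref{eq:main} with $\mathsf r_{\xi'}$ in place of $\sI_{\xi'}$ and the diagonal class in place of $\sK$. By Proposition \ref{prop:K}, it remains to prove
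\begin{equation}\label{eq:row}
\mathsf r_{\xi'}(z)[f]=\sI_{\xi'}(f;z)\qquad\text{for all }\xi'\in\fB\text{ and all weight functions }f .
\end{equation}
Since $\Omega^X$ is defined over $\FF$ and $\sR$ is unique, $\sR$ is defined over $\FF$. Both sides of \eqref{eq:row} are thus compatible with Galois conjugation, and it suffices to treat $\xi'=\xi$.

We first find the initial value. On the open part $\M_{g,2}$,
\[
\Omega^X_{g,2}(\gamma,\mathbf e)=\sum_{\xi'}\Delta(\xi')^{g-1}\exp\Bigl(\sum_jt'_j(\xi')\kappa_j\Bigr)\ \mathsf r_{\xi'}(\psi_1)\gamma\ \ \mathsf r_{\xi'}(\psi_2)\mathbf e
\]
for certain scalars $t_j'$. For $g\gg j$, the monomials of degree $j$ in $\psi_1,\psi_2$ and the $\kappa$ classes are linearly independent \cite{Lo}. The coefficient of $\psi_1^j$ is $\Delta(\xi)^{g-1}[z^j]\,\mathsf r_\xi(z)\gamma$. So $\mathsf r_\xi(z)\gamma\in\KK[\![q,z]\!]$. At $q=0$ the left side is $\gamma|_\fp\,e(\mathbb E^\vee\otimes T_\fp X)/e(T_\fp X)$, where $\mathbb E$ is the Hodge bundle. Mumford's formula
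\[
\mathrm{ch}_{2j-1}\mathbb E=\frac{B_{2j}}{(2j)!}\bigl(\kappa_{2j-1}-\psi_1^{2j-1}-\psi_2^{2j-1}\bigr)\quad\text{on }\M_{g,2}
\]
then gives $\mathsf r_\xi(z)\gamma|_{q=0}=\sB_\fp(z)\,\gamma|_\fp$.

By the divisor equation, shifting $\Omega^X$ along $H_i$ rescales $q_i$. So the flatness equation for $\sR$ (see \cite{Gi,Te} and \cite[Section 2]{PT}) says that $\phi=e^{-\mathsf u/z}\Delta(\xi)^{-1/2}\mathsf r_\xi(z)$ satisfies
\[
(-z\vartheta_i+H_i|_\fp)\,\phi(\gamma)=\phi(H_i\star\gamma).
\]
By \eqref{eq:qde} and \eqref{eq:laplace}, the same holds with $\sI_\xi$ in place of $\mathsf r_\xi$. As the eigenvalue is simple, the two solutions differ by a scalar series in $z$ killed by all $\vartheta_i$. They agree at $q=0$ by Lemma \ref{lem:laplace}. This proves \eqref{eq:row}. \qed

\part{The large framing limit}

\section{Proof of Theorem \ref{thm:limit}}\label{sec:limit}

Let $W'$ be the new framing, of dimension vector $w'$. If $f$ comes from a cycle on $Z$, then $f^\sharp$ comes from its product with $\Hom(W',V)\times\{0\}$. Passing from $X$ to $X'$ adds $r'\cdot\#\{k:d_k\ne0\}$ to both sides of \eqref{eq:window}. So $f^\sharp$ is a weight function.

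\subsection{Fixed loci}
Let $\CC^*$ scale $W'$, with parameter $t$. It preserves the symplectic form. Its fixed components are
\[
F_u=\M_\theta(v-u,w)\times\M_\theta(u,w'),\qquad0\le u\le v,
\]
and $F_0=X$. On $F_u$ the Chern roots are $x+t\delta$, where $\delta$ is the indicator vector of a set of indices of type $u$. The codimension of $F_u$ is $2c_u$, where
\[
c_u=r'(n-|u|)+\ell(\delta)
\]
and $\ell$ refers to $X$. By the choice of $r'$, we have $c_u<c_0=r'n$ for $u\ne0$.

Let $\iota_u$ embed $F_u$ in the corresponding fixed component of the ambient space. By the excess intersection formula, $e(E^{\ne0})\,\iota_{u*}([f^\sharp]|_{F_u})$ is the polynomial $e(E)f^\sharp$ evaluated at $x+t\delta$. Since $\iota_{u*}$ is injective, \eqref{eq:window} gives
\begin{equation}\label{eq:growth}
[f^\sharp]|_{F_u}=O(t^{c_u}),\qquad[f^\sharp]|_{F_0}=t^{c_0}[f]+O(t^{c_0-1}).
\end{equation}

We apply virtual localization \cite{GP} for this $\CC^*$ and expand in $t^{-1}$. In a fixed stable map, an \emph{edge} is a component on which the action is nontrivial. It has at most two special points. A \emph{vertex} is a maximal connected subcurve on which the action is trivial.

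\subsection{Tails}
Consider the unmarked connected subcurves of genus $0$ that are attached to the rest of the curve at a single node, through an edge of the subcurve. A \emph{tail} is a maximal such subcurve. By maximality, it is attached to a vertex.

The sum over all tails at a point of a vertex over $F_u$ is an insertion $\varepsilon_u(\psi)$ at that point. Here $\varepsilon_u(z)$ is the contribution to
\[
\sum_{\beta\ne0}q^\beta\,\ev_*\frac{[\Mbar_{0,1}(X',\beta)]^\vir}{-z-\psi}\Big|_{F_u}
\]
of the fixed loci on which the marking lies on an edge. It is a series in $z$ and $t^{-1}$, homogeneous of degree $1$. Its coefficients are nonlocalized classes, because $\ev$ is proper. The symplectic form gives a surjective cosection of weight $h$ \cite[Chapter 7]{MO}. It is $\CC^*$-invariant, so the virtual class of each of these fixed loci is divisible by $h$. Thus $\varepsilon_u/h$ has degree $0$, and
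\begin{equation}\label{eq:tail}
\varepsilon_u(z)=(\text{a multiple of the unit, independent of }z)+O(t^{-1}).
\end{equation}

\subsection{The order in $t$}
Remove the tails, and let $\phi$ be the remaining map. Every remaining edge has two special points, so it has no moving infinitesimal automorphism. There is at least one vertex, because $2g-2+N>0$.

We compute the virtual rank of the moving part of $R\Gamma(\phi^*TX')$, following \cite{TY}. A vertex of genus $g_{\mathsf v}$ over $F_u$ contributes $2c_u(1-g_{\mathsf v})$, since the normal bundle of $F_u$ is symplectic. A node lying on an edge contributes $-2c_u$. An edge joining $F_u$ to $F_{u'}$ contributes $c_u+c_{u'}$. Indeed, its character is
\[
\Xi=\frac{T_0}{1-\tau^{-1}}+\frac{T_\infty}{1-\tau}
\]
with $T_0,T_\infty$ self-dual, and so $\Xi+\Xi^\vee=T_0+T_\infty$.

Let $N_{\mathsf v}$ be the number of markings and remaining edge ends at $\mathsf v$, and let $c_{\mathsf v}$ be the corresponding $c_u$. Each node between a vertex and an edge has a moving smoothing parameter. By \eqref{eq:growth} and \eqref{eq:tail}, the contribution has order in $t$ at most
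\begin{equation}\label{eq:order}
\sum_{\mathsf v}c_{\mathsf v}\,(2g_{\mathsf v}-2+N_{\mathsf v})-\#\{\text{nodes between a vertex and an edge}\}.
\end{equation}
The numbers $2g_{\mathsf v}-2+N_{\mathsf v}$ add up to $2g-2+N$. They are nonnegative, because the tails have been removed. So \eqref{eq:order} is at most $c_0(2g-2+N)$, with equality only for a single vertex over $X$ and no edges.

In that case the inverse Euler class of the moving part is $t^{2c_0(g-1)}(1+O(t^{-1}))$; there is no sign since $r'$ is even. By \eqref{eq:tail} and the unit axiom, tails do not contribute to the leading term. What remains is $\Omega^X_{g,N}([f_1],\dots,[f_N])$. \qed

\section{Proofs of Theorems \ref{thm:all}(a) and \ref{thm:one}}

\subsection{Solutions indexed by partitions}

\begin{lemma}\label{lem:roots}
The system \eqref{eq:bethe-inst} has a unique solution of the form \eqref{eq:xi}. At this solution every weight, every root and $\det L$ is a power of $Q$ times a unit of $\KK[\![Q]\!]$.
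\end{lemma}

\begin{proof}
Put $\rho_k=\prod_{l\ge k}y_l$, with $\rho_k=1$ for boxes outside the diagram. If $l>k$ are boxes of the diagram, then $\rho_l-\rho_k$ is $\rho_l$ times a unit of $\KK[\![y]\!]$.

We list the factors of the $k$-th equation that vanish at $y=0$, up to units. Each of the boxes $k-(1,0)$, $k-(0,1)$ that is present gives $\rho_k$, and so does $x_k-a_\beta$ if $k=(1,1)$. The box $k-(1,1)$, if present, gives $\rho_k^{-1}$. Together these give exactly one factor $\rho_k$. Including the three boxes above $k$, the left side of \eqref{eq:bethe-inst} is a unit times
\[
\frac{\rho_k\,\rho_{k+(1,1)}}{\rho_{k+(1,0)}\,\rho_{k+(0,1)}}=y_k .
\]
So the system reads $y_k\cdot(\text{unit})=Q$, and the inverse function theorem applies. The same description gives the claim on weights and roots. The passage from $\log y$ to $\log\rho$ is unitriangular, so $\det L$ is $\prod\rho_k^{-1}$ times a unit.
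\end{proof}

\subsection{Proof of Theorem \ref{thm:all}(a)}
Apply Theorem \ref{thm:limit} with $X'=\M(r+r',n)$. Lemma \ref{lem:roots} gives one Bethe solution of $X'$ for each of its fixed points. By Theorem \ref{thm:all}(b), there are no others. They are indexed by pairs $(\bl,\bl')$, where $\bl'$ has the new colors. Put $u=|\bl'|$.

The factors of \eqref{eq:bethe-inst} involving $t$ come in pairs with ratio $1+O(t^{-1})$. So the proof of Lemma \ref{lem:roots} works over $\KK(b)[\![t^{-1}]\!]$. Let
\[
\mathcal O=\KK(b)[\![t^{-1},Q]\!][Q^{-1}].
\]
At each solution, $\det L$ is a unit of $\mathcal O$, and every weight or root is a unit or $t$ times a unit. Hence $\Delta\in t^{2c_u}\mathcal O^\times$. Moreover, each coefficient of $\sI_\xi(f;z)$ is an $\mathcal O$-linear combination of Taylor coefficients of $f$ at $\xi$.

By \eqref{eq:window}, $f^\sharp(x+t\delta)$ has degree at most $c_u$ in $t$. By \eqref{eq:K}, the kernel of $X'$ at $(x+t\delta,y+t\delta')$ has degree at most $c_u+c_{u'}$. The denominators of these functions are products of weights of $E$. So their Taylor coefficients at the solutions lie in $t^{c_u}\mathcal O$ and $t^{c_u+c_{u'}}\mathcal O$.

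A term of \eqref{eq:main} for $X'$ therefore has order at most $\sum c_{\mathsf v}(2g_{\mathsf v}-2+N_{\mathsf v})$ in $t$, where $N_{\mathsf v}$ is the valence. As $\Gamma$ is stable, the term survives in the limit only if $\bl'=\varnothing$ at every vertex. For such solutions, $\xi$ and $\sI_\xi$ tend to $\xi^\bl$ and $\sI_{\xi^\bl}$. The leading coefficients of $\Delta$, of the kernel and of $f^\sharp$ are the functions $\Delta$, $\sK$ and $f$ of $X$. Divisibility of the numerator of \eqref{eq:edge} by $z+z'$ passes to the limit. We obtain \eqref{eq:main} for $X$. \qed

\subsection{Proof of Theorem \ref{thm:one}}
Take $(g,N)=(1,1)$ in \eqref{eq:main}, and recall that $\int\psi_1=\int\kappa_1=\frac1{24}$. By \eqref{eq:first-order}, $t_1=-\nu$. So the graph without edges contributes $\frac1{24}\cD f$. The constant term of $\mathsf E_{\xi,\xi}$ is $-(\cD_x\sK+\nu\Delta)$. So the graph with one loop contributes $-\frac12f\,(\nu+\cD_x\sK/\Delta)$. Summing over $\xi=\xi^\bl$ proves the theorem. \qed

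\end{document}
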